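\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sS}{\mathsf S}
\newcommand{\spec}{\operatorname{sp}}

\title[Global Landau damping for the Vlasov-HMF model]{Global nonlinear Landau damping near inhomogeneous stationary states of the Vlasov-HMF model}
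\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider linearly stable inhomogeneous stationary states of the Vlasov-HMF model which are supported inside the separatrix and constant near the centre. Faou, Rousset and Seetohul proved that even Sobolev perturbations of size $\eps$ are damped up to times of order $1/\eps$. We prove nonlinear Landau damping and scattering for all times, without symmetry, when the Fourier transforms of the state and of the perturbation decay like $\exp(-\lambda\log^2|\xi|)$ with $\lambda$ large. This covers every Gevrey class. We show that the result is false for small $\lambda$. In Sobolev spaces of high order, we show that the damping estimates last for a time $\eps^{-1}\exp(c\sqrt{\log(1/\eps)})$, and that this is optimal up to the value of $c$.
\end{abstract}

\maketitle

\section{Introduction}

The Vlasov-HMF (Hamiltonian mean-field) model for a density $f(t,x,v)$ on $\T\times\R$ is
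\begin{equation}\label{hmf}
\partial_tf+v\partial_xf-M(t)\sin(x-X(t))\,\partial_vf=0,\qquad
M(t)e^{iX(t)}=\int_{\T\times\R}e^{ix}f\,dx\,dv .
\end{equation}
Here $\T=\R/2\pi\mathbb Z$ has total measure one, and $M\ge0$ is the magnetization. Smooth solutions are global. We study their behaviour as $t\to\infty$ near a stationary state with $M\neq0$.

Near homogeneous states of Vlasov equations on the torus, nonlinear Landau damping was proved by Mouhot and Villani \cite{MV}; see \cite{BMM,GNR,IPWW} for the Gevrey theory. For Vlasov--Poisson, chains of plasma echoes obstruct a Sobolev theory \cite{Bed,Zil,Luo}. For the HMF model near homogeneous states, Sobolev regularity is enough \cite{FR}.

Near inhomogeneous states, the linearized HMF equation was studied by Faou, Horsin and Rousset \cite{FHR} and by Bian, Grenier, Huang and Pausader \cite{BGHP}. The nonlinear results for trapped particles that we know of hold on finite time intervals. Chaturvedi and Luk \cite{CL} reach the time $\eps^{-1}(\log\eps)^{-2}$ for Vlasov--Poisson in a Kepler potential, and raise the question of Gevrey data. The closest work is that of Faou, Rousset and Seetohul \cite{FRS}. For even perturbations of size $\eps$ in $H^\sigma$, $\sigma\ge6$, they prove that the magnetization of the modulated perturbation is $O(\eps\la t\ra^{1-\sigma})$ for $t\le1/(C\eps)$. They leave open whether more regularity gives a longer time, since the nonlinearity is not a convolution in action-angle variables. We show that it gives all times, and we determine how much regularity is needed.

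The map $f\mapsto af(at,x,v/a)$ preserves \eqref{hmf} and multiplies $M$ by $a^2$. We therefore only consider stationary states of magnetization one:
\[
\eta=\Gamma(h),\qquad h=\frac{v^2}2-\cos x,\qquad \int\cos x\;\eta\,dx\,dv=1 .
\]
Let $\varphi^t_M$ be the Hamiltonian flow of $v^2/2-M\cos x$, and $\varphi^t=\varphi_1^t$. We set
\[
K_c(t)=\frac d{dt}\int\Gamma'(h)\cos x\;(\cos x)\circ\varphi^t\,dx\,dv,\qquad
P(t)=\int\Gamma'(h)\sin x\;(v\circ\varphi^t)\,dx\,dv,
\]
\[
D_c(z)=1-\int_0^\infty e^{-zt}K_c(t)\,dt,\qquad D_s(z)=\int_0^\infty e^{-zt}P(t)\,dt .
\]

\begin{assumption}\label{ass}
The function $\Gamma\ge0$ is smooth. For some $\kappa\in(0,1)$, it is constant on $[-1,-1+\kappa]$ and vanishes on $[1-\kappa,\infty)$. Moreover:
\begin{itemize}
\item[(P1)] $D_c(z)\ne0$ for $\Re z\ge0$;
\item[(P2)] $D_s(z)\ne0$ for $\Re z\ge0$.
\end{itemize}
Condition (P2) may be omitted when the perturbation is even under $(x,v)\mapsto(-x,-v)$.
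\end{assumption}

The support condition and the Penrose condition (P1) are those of \cite{FRS}. We do not need $\eta$ to belong to a branch of stationary states. The dispersion function of odd perturbations is $z^2D_s(z)$. Its double zero comes from the translation and Galilean invariances \cite{BGHP}, and (P2) says that it has no other zero.

We write $\cK=\{|h|\le1-\kappa\}$, $\la t\ra=\max(1,|t|)$, $\|u\|_n=\max_{|\alpha|\le n}\|\partial^\alpha u\|_{L^\infty}$, and
\[
\|u\|_{\cA_\lambda}=\sup_{n\ge0}e^{-n^2/(4\lambda)}\|u\|_n .
\]
Up to an arbitrarily small change of $\lambda$, a compactly supported $u$ belongs to $\cA_\lambda$ exactly when $|\hat u(\xi)|\le Ce^{-\lambda\log^2\la\xi\ra}$. Every Gevrey class is contained in every $\cA_\lambda$.

The states built in \cite{FRS} are Gevrey if the cut-off functions used there are. The next statement also provides (P2).

\begin{proposition}\label{exist}
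There are Gevrey stationary states satisfying Assumption \ref{ass}, including (P2).
\end{proposition}

Our main result is the following. We denote by $\bar v=\int vf/\int f$ the conserved mean velocity.

\begin{theorem}[Global damping]\label{global}
There is $\lambda_*>0$, depending only on $\kappa$, with the following property. Let $\lambda\ge17\lambda_*$ and let $\eta\in\cA_\lambda$ satisfy Assumption \ref{ass}. There are $\eps_0,C>0$ such that, if
\[
f^0=\eta+\eps r^0,\qquad \operatorname{supp}r^0\subset\cK,\qquad \|r^0\|_{\cA_\lambda}\le1,\qquad 0<\eps\le\eps_0,
\]
then the solution of \eqref{hmf} with datum $f^0$ satisfies
\begin{equation}\label{decay}
|\dot M(t)|+|\dot X(t)-\bar v|\le C\eps\,e^{-(\lambda-\lambda_*)\log^2\la t\ra}\qquad\text{for all }t\ge0 .
\end{equation}
Moreover there are $M_\infty$, $X_\infty$ and $f_\infty$ such that, for all $n$ and all $t\ge0$,
\[
|M_\infty-1|+|X_\infty|+\|f_\infty-\eta\|_n\le C_n\eps,
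\]
\begin{equation}\label{scat}
\big\|f(t,X_\infty+\bar vt+\cdot\,,\bar v+\cdot\,)-f_\infty\circ\varphi^{-t}_{M_\infty}\big\|_n\le C_n\eps\,e^{-(\lambda-\lambda_*)\log^2\la t\ra}.
\end{equation}
\end{theorem}

In particular, in the moving frame, $f(t)$ converges weakly to the average of $f_\infty$ along the orbits of $\varphi_{M_\infty}^t$. This average is an inhomogeneous stationary state. In finite regularity the same proof goes beyond the time $1/\eps$.

\begin{theorem}[Sobolev data]\label{sobolev}
There is $c_1>0$, depending only on $\kappa$, with the following property. Let $\eta$ satisfy Assumption \ref{ass}, let $\sigma\ge40$ be an integer, and let $\sigma/2\le\sigma'\le\sigma-20$. If $f^0=\eta+\eps r^0$ with $\operatorname{supp}r^0\subset\cK$, $\|r^0\|_{H^\sigma}\le1$ and $\eps$ small enough, then
\[
|\dot M(t)|+|\dot X(t)-\bar v|\le \frac{C\eps}{\la t\ra^{\sigma'}}\qquad\text{for}\quad
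0\le t\le\frac1\eps\exp\Big(c_1\sqrt{(\sigma-\sigma')\log(1/\eps)}\Big).
\]
\end{theorem}

Both results are optimal up to the values of the constants.

\begin{theorem}[Optimality]\label{sharp}
Let $\eta$ be Gevrey and satisfy Assumption \ref{ass}, except possibly (P2). There are $\lambda_\sharp,C_1>0$ for which the following holds. In each of the two cases below, there are an even smooth datum $f^0\ge0$ with $\operatorname{supp}(f^0-\eta)\subset\cK$, and a time $t\ge1/\eps$, such that
\[
|\dot M(t)|\ge t^{-6}.
\]
\begin{itemize}
\item[(i)] For every $\eps\in(0,1)$, one can have $\|f^0-\eta\|_{\cA_{\lambda_\sharp}}\le\eps$.
\item[(ii)] For every integer $\sigma\ge1$ and every $\eps$ small enough, one can have
\[
\|f^0-\eta\|_{H^\sigma}\le\eps\qquad\text{and}\qquad t\le\frac1\eps\exp\Big(C_1\sqrt{\sigma\log(1/\eps)}\Big).
\]
\end{itemize}
\end{theorem}

Thus $\exp(-\lambda\log^2|\xi|)$ is the threshold for uniform fast damping. Taking $\sigma'=\sigma/2$, we see that the two Sobolev time scales agree in their dependence on both $\eps$ and $\sigma$.

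We do not determine the critical value of $\lambda$, nor the fate of the solutions of Theorem \ref{sharp} after the time $t$. We keep the support conditions of \cite{FRS}. For $t\le1/(C\eps)$, the result of \cite{FRS} has a better exponent than Theorem \ref{sobolev} and needs fewer derivatives.

Let us describe the mechanism. Suppose that near the time $s$ the field oscillates with frequency $\nu$. It excites the angular harmonic $k$ on the orbits of frequency $p=\nu/k$. Together with the harmonic $\ell-k$ of the perturbation, where $0<\ell<k$, this produces an echo at the time $t=ks/\ell$, amplified by a factor $\eps te^{-c(k+\ell)}$. The echo excites all the harmonics again, so the harmonic index does not have to decrease along a chain of echoes.

The quantity which does decrease is the frequency \emph{in time}. The echo oscillates with frequency $\ell p\le\nu-p$, and $p$ is bounded from below on $\cK$. A chain of $N$ echoes must therefore use harmonics of sizes at least $c,2c,\dots,Nc$. Its total gain is at most $(\eps t)^Ne^{-cN^2}\le\exp(C\log^2\la\eps t\ra)$. This is made precise in Lemma \ref{chain}.

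Weighing the gain along a chain of echoes against the regularity of the data goes back to \cite{MV}. Our moving frame is a variant of the modulation of \cite{FRS} and of the dynamical action-angle variables of \cite{CL}; as in \cite{CL}, the unknown is the time derivative of the field. For Theorem \ref{sharp} we add a wave packet to a slowly varying background, as in \cite{Bed}, and we conclude by an argument in the style of Guo and Strauss \cite{GS}.

Constants $C,c>0$ may depend on $\eta,\kappa,\lambda,\sigma$, but never on $\eps$, on time or on the number $n$ of derivatives. We write $\Lambda_n$ for any quantity of the form $(C(n+1))^{C(n+1)}$.

\section{Action-angle coordinates}

We recall some classical facts; see \cite[Section 7]{FHR} and \cite{BF}. The frequency $\omega(h)$ of the trapped orbits is analytic, satisfies $\omega'<0$, and maps $(-1,1)$ onto $(0,1)$. We use $p=\omega(h)$ in place of the action. This gives analytic coordinates $(\theta,p)\in\T\times(0,1)$ on $\{|h|<1\}$, in which
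\[
\cT:=v\partial_x-\sin x\,\partial_v=p\,\partial_\theta,\qquad dx\,dv=J(p)\,d\theta\,dp,\qquad J>0 .
\]
The symmetry $(x,v)\mapsto(-x,-v)$ becomes $\theta\mapsto\theta+\pi$. We write $u=\sum u_\ell(p)e^{i\ell\theta}$, and $\sS_tu(\theta,p)=u(\theta-tp,p)$.

The coefficients $C_\ell$ of $\cos x$ vanish for odd $\ell$, and the coefficients $S_\ell$ of $\sin x$ vanish for even $\ell$. Let $q=q(p)\in(0,1)$ be Jacobi's nome, which is analytic in $p$. With the origin of $\theta$ on $\{x=0\}$,
\begin{equation}\label{coef}
C_\ell=\frac{4p^2|\ell|q^{|\ell|/2}}{1-q^{|\ell|}}\quad(\ell\ne0\text{ even}),\qquad
|S_\ell|=\frac{4p^2|\ell|q^{|\ell|/2}}{1+q^{|\ell|}}\quad(\ell\text{ odd}).
\end{equation}

Fix an interval $I=[p_-,p_+]\subset(0,1)$ whose interior contains $\omega([-1+\kappa,1-\kappa])$. For functions whose gradient is supported in $\T\times I$, the norms $\|\cdot\|_n$ in the two coordinate systems agree up to a factor $\Lambda_n$. We set $\la u,\psi\ra=\int_{\T\times I}u\psi J\,d\theta\,dp$.

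We shall use the following pairs of operators and of test functions:
\begin{equation}\label{Lpsi}
\cL=(v\partial_v-1,\ \partial_x),\qquad
\psi=\big(-\tfrac12v\sin x,\ \ v\cos x+2\sin x-v\big).
\end{equation}
Since $\psi^1=\frac12\cT\cos x$ and $\psi^2=\cT(\sin x-2v-x)$, the average of $\psi$ in $\theta$ is zero. Note also that $\psi^2=-(\cT+1)^2v$. In the new coordinates $\cL=A\partial_\theta+B\partial_p-e_1$, where $e_1=(1,0)$. The functions $A,B,\psi$ are analytic, so their Fourier coefficients satisfy
\begin{equation}\label{analytic}
\|A_k\|_{C^n(I)}+\|B_k\|_{C^n(I)}+\|J\psi_k\|_{C^n(I)}\le\Lambda_ne^{-2c_0|k|},
\end{equation}
with $c_0>0$ depending only on $I$. Finally $B^1=\omega'(h)v^2=2\omega'(h)(h+\cos x)$, so that
\begin{equation}\label{Bpsi}
B^1_k=2\omega'(h)C_k,\qquad \psi^1_k=\tfrac i2kpC_k\qquad(k\ne0).
\end{equation}

\section{Two technical lemmas}

For $U$ supported in $I$, let $\hat U(\xi)=\int e^{-ip\xi}U(p)\,dp$.

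\begin{lemma}\label{ipp}
We have $\la\xi\ra^n|\hat U(\xi)|\le\|U\|_n$ and $\int\la\xi\ra^n|\hat U|\,d\xi\le4\|U\|_{n+2}$. Moreover, let $k,\ell$ be integers with $\ell\neq0$. Suppose that either $k/\ell<1$ and $0\le s\le t$, or $k/\ell>1$ and $s\ge\max(t,0)$. Then
\begin{equation}\label{nonres}
|\ell t-ks|\ge\max(s,|t|).
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow by integration by parts. For \eqref{nonres} we may assume $\ell>0$. In the first case $\ell t-ks\ge t+(\ell-1)(t-s)$. In the second case $ks-\ell t\ge s+\ell(s-t)$.
\end{proof}

\begin{lemma}\label{resolvent}
Let $K\in L^1(\R_+)$ be matrix valued, with $\det(1-\int_0^\infty e^{-zt}K\,dt)\ne0$ for $\Re z\ge0$. If $K_*\in L^1(\R_+)$ is close enough to $K$, then $\delta_0-K_*$ has a convolution inverse $\cR=\delta_0+R$ supported in $\R_+$, and
\[
\|R\|_{L^1}\le C,\qquad\|t^nR\|_{L^1}\le\Lambda_n\|t^nK_*\|_{L^1}\quad(n\ge1).
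\]
\end{lemma}

\begin{proof}
For $K_*=K$, the existence of $R\in L^1$ is the Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}. A Neumann series extends it, with a uniform bound, to a neighbourhood of $K$.

Differentiating the Laplace transform gives $tR=\cR*(tK_*)*\cR$. By induction, $t^nR$ is a sum of at most $\Lambda_n$ convolution products. Each has $i+1$ factors $\cR$ and $i\le n$ factors $t^{j_1}K_*,\dots,t^{j_i}K_*$, with $\sum j_r=n$. By H\"older's inequality, $\prod_r\|t^{j_r}K_*\|_{L^1}\le\|K_*\|_{L^1}^{i-1}\|t^nK_*\|_{L^1}$.
\end{proof}

\section{Stable stationary states: proof of Proposition \ref{exist}}

We use the sign argument for monotone states, as in \cite{FRS,BGHP}. Expanding in $\theta$ gives, for $\Re z>0$,
\[
D_c(z)=1-\int_0^\infty\frac{\nu^2\,\mathsf c(\nu)}{z^2+\nu^2}\,d\nu,\qquad
D_s(z)=\int_0^\infty\frac{\mathsf s(\nu)}{z^2+\nu^2}\,d\nu .
\]
Here $\mathsf c(\nu)=-2\sum_{\ell\ge1}\ell^{-1}(\Gamma'J|C_\ell|^2)(\nu/\ell)$, with $\Gamma'$ regarded as a function of $p$, and $\mathsf s$ is defined in the same way with $S_\ell$. Both functions are smooth and rapidly decreasing.

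Let $\phi$ and $\Gamma_1$ be nonincreasing Gevrey functions which vanish on a neighbourhood of $[1,\infty)$. We take $\phi=1$ near $(-\infty,0]$, and $\Gamma_1'(h)<0$ exactly when $\frac1{10}<\omega(h)<\frac12$. Set
\[
\Gamma(h)=Z_\delta^{-1}\Big(\delta^{-1}\phi\big((1+h)/\delta\big)+\delta\,\Gamma_1(h)\Big),
\]
where $Z_\delta$ is chosen so that $\int\cos x\,\eta=1$. As $\delta\to0$, $Z_\delta$ has a positive limit. By \eqref{coef}, for small $\delta$, the function $\mathsf c$ is positive on $(\frac15,\infty)$, the function $\mathsf s$ is positive on $(\frac1{10},\infty)$, and both vanish elsewhere.

If $z^2\notin\R$, the imaginary parts of $D_c(z)$ and $D_s(z)$ are nonzero. By the Plemelj formula, the same is true of $D_c(i\nu)$ for $|\nu|>\frac15$ and of $D_s(i\nu)$ for $|\nu|>\frac1{10}$. For the remaining values of $z$ we have $D_s(z)>0$ and $D_c(z)\ge D_c(i/5)$.

It remains to see that $D_c(i/5)>0$. The contribution of $\Gamma_1$ to $1-D_c(i/5)$ is $O(\delta)$. By Parseval's identity, that of $\phi$ is at most $C\delta^{-2}\int_{\{1+h\le\delta\}}(1-\cos x)^2\,dx\,dv=O(\delta)$. This concludes the proof for small $\delta$. \qed

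\section{Proof of Theorems \ref{global} and \ref{sobolev}}

\subsection{Choice of the moving frame}

As long as $M>0$, set
\begin{equation}\label{frame}
\tau(t)=\int_0^t\sqrt{M(s)}\,ds,\qquad
F(\tau,x,v)=M^{-1/2}f\big(t,X+x,\bar v+\sqrt M\,v\big),
\end{equation}
\[
\beta(\tau)=\Big(\frac{\dot M}{2M^{3/2}},\ \frac{\dot X-\bar v}{\sqrt M}\Big).
\]
In these variables the equation is exactly quadratic, and its coefficients do not depend on time.

\begin{lemma}
With the notation \eqref{Lpsi},
\begin{equation}\label{eqF}
\partial_\tau F+\cT F=\beta\cdot\cL F,\qquad \beta=\int F\psi\,dx\,dv .
\end{equation}
\end{lemma}

\begin{proof}
In the new variables the characteristics are $x'=v-\beta^2$, $v'=-\sin x-\beta^1v$, and along them $F'=-\beta^1F$. This is the first equation. By construction,
\[
\int\cos x\,F=1,\qquad\int\sin x\,F=0,\qquad\int vF=0 .
\]
Differentiating the first two identities gives $2\beta^1=-\int v\sin x\,F$ and $\beta^2=\int v\cos x\,F$. The last two identities allow us to add $\int(2\sin x-v)F$ to $\beta^2$.
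\end{proof}

The added terms remove the double zero of the odd dispersion function. Indeed, the Volterra kernel of the linearization of \eqref{eqF} at $\eta$ is
\[
K^{ij}(t)=\int(\cL^j\eta)\,(\psi^i\circ\varphi^t)\,dx\,dv,\qquad t\ge0 .
\]
It is diagonal by parity. We have $\cL^2\eta=\Gamma'\sin x$, and $\cL^1\eta-2\Gamma'\cos x$ is a function of $h$. Hence $K^{11}=K_c$ and $K^{22}=-(\partial_t+1)^2P$. Moreover $P(0)=0$ and $P'(0)=-\int\sin x\,\partial_x\eta=1$. Therefore
\[
\det\Big(1-\int_0^\infty e^{-zt}K\,dt\Big)=(z+1)^2D_c(z)D_s(z),
\]
and Lemma \ref{resolvent} applies to $K$. For even data, $X=\bar v=\beta^2=0$. We then discard the second components everywhere, and only (P1) is used.

From now on we write $t$ for the rescaled time $\tau$, except when we return to \eqref{hmf}.

\subsection{Perturbation equations}

Let $d_j\ge1$ be a nondecreasing log-convex sequence such that $\|\eta\|_{j+1}+\|r^0\|_j\le d_j$. For Theorem \ref{global} we take $d_j=Ce^{(j+1)^2/(4\lambda)}$. For Theorem \ref{sobolev} we take $d_j=C$, and we only use $j\le\sigma-2$. Initially $|M-1|+|X|+|\bar v|\le C\eps$, so
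\begin{equation}\label{init}
\|F(0)-\eta\|_j\le\Lambda_j\,\eps\, d_j .
\end{equation}
Define $b_n(t)=\int_0^t\la s\ra^{n+1}|\beta(s)|\,ds$. We work on an interval $[0,T]$ on which
\begin{equation}\label{small}
\varrho:=\eps+b_3(T)\le\varrho_0,
\end{equation}
where $\varrho_0\le1$ is a small constant.

When $\eps+b_0$ is small, $M$ stays close to $1$ and $p$ varies little along the characteristics. So $\nabla F$ stays supported in the interior of $\T\times I$. Since $\psi$ has zero average in $\theta$, we then have $\beta=\la F,\psi\ra$. The profile $G(t)=\sS_{-t}F(t)$ solves
\begin{equation}\label{eqG}
\partial_tG=\beta\cdot(W\cdot\nabla G-e_1G),\qquad \beta(t)=\la\sS_tG(t),\psi\ra,
\end{equation}
where $W(t,\theta,p)=(A-tB,B)(\theta+tp,p)$. We put $g=G-\eta$.

\subsection{Estimate of the profile}

\begin{proposition}\label{profile}
Under \eqref{small}, for $0\le t\le T$,
\begin{equation}\label{estg}
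\|g(t)\|_n\le\Lambda_n\big((\eps+b_0(t))\,d_n+b_n(t)\big).
\end{equation}
In particular $\|g(t)\|_3\le C\varrho$.
\end{proposition}

\begin{proof}
Let $I'\subset(0,1)$ be a slightly larger interval than $I$. For some $r>0$, the field $W(t)$ is holomorphic in the complex $r/\la t\ra$-neighbourhood of $\T\times I'$. There $|W|\le C\la t\ra$ and $|DW|\le C\la t\ra^2$.

Let $\Psi_t$ send a point at time $t$ to the foot of its characteristic at time $0$. Since $b_1\le\varrho_0$, Gronwall's lemma shows that $\Psi_t$ is holomorphic in the $r/(2\la t\ra)$-neighbourhood of $\T\times I$, with $|D\Psi_t|\le2$. As $\partial_t\Psi_t=D\Psi_t\,(\beta\cdot W)$, we have $|\partial_t\Psi_t|\le C\la t\ra|\beta(t)|$ on this neighbourhood. Cauchy's estimates then give, on $\T\times I$,
\[
\|\Psi_t-\mathrm{id}\|_j\le\Lambda_jb_j(t).
\]

The sequences $b_j$ and $\bar b_j=1+b_j$ are log-convex. Let $\Psi^a=\mathrm{id}+a(\Psi_t-\mathrm{id})$ with $0\le a\le1$, and suppose that $\|u\|_j\le\Lambda_jd_j$ for $j\le n$. By the Fa\`a di Bruno formula, a derivative of order $n\geq 1$ of $u\circ\Psi^a$ is bounded by $\Lambda_n$ times the largest of the products
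\[
d_i\,\bar b_{j_1}\cdots\bar b_{j_i}\le\bar b_1^{\,i-1}d_i\,\bar b_{n-i+1}\le2^{i-1}\max(d_1\bar b_n,d_n\bar b_1),
\]
where $j_r\ge1$ and $\sum j_r=n$. Both inequalities follow from log-convexity. Hence $\|u\circ\Psi^a\|_n\le\Lambda_n(d_n+b_n)$.

Now
\[
e^{\int_0^t\beta^1}G(t)-\eta=g(0)\circ\Psi_t+\int_0^1(D\eta\circ\Psi^a)(\Psi_t-\mathrm{id})\,da .
\]
We apply the composition bound to $g(0)/\eps$, using \eqref{init}, and to $D\eta$. We conclude by the Leibniz rule, since log-convexity gives
\[
(d_i+b_i)b_{n-i}\le(d_0+b_0)b_n+(d_n+b_n)b_0 . \qedhere
\]
\end{proof}

\subsection{Evolution of $\beta$}\label{evol}

In this subsection we only use that $b_0$ is small and that $\nabla F$ is supported in $\T\times I$. Fix a time $t_0\ge0$ and a function $G_*=\eta+g_*$ with gradient supported in $\T\times I$ and $\|G_*\|_1\le C$. Integrating \eqref{eqG} gives, for $t\ge t_0$,
\begin{equation}\label{volterra}
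\beta(t)=\la\sS_tG(t_0),\psi\ra+\int_{t_0}^t\cG(t,s)\beta(s)\,ds+\cN(t),
\end{equation}
where
\[
\cG^{ij}(t,s)=\la\sS_{t-s}\cL^j\sS_sG_*,\psi^i\ra,\qquad
\cN(t)=\int_{t_0}^t\big\la\beta(s)\cdot\cL\,\sS_s(G(s)-G_*),\sS_{s-t}\psi\big\ra\,ds .
\]
After an integration by parts, the last integrand is at most $C\la t\ra|\beta(s)|\,\|G(s)-G_*\|_0$. The difference $G-G_*$ solves the transport equation in \eqref{eqG} with a source of size $C\la s\ra|\beta(s)|$. Hence, with $m(t)=\sup_{[t_0,t]}|\beta|$,
\begin{equation}\label{estN}
|\cN(t)|\le C\la t\ra^2m(t)\big(\|G(t_0)-G_*\|_0+\la t\ra^2m(t)\big).
\end{equation}

Let $G_j$ denote the Fourier coefficients of $G_*$. Expanding in $\theta$, we find
\begin{equation}\label{kernel}
\cG(t,s)=\sum_{\ell\ne0,\ k}\big(\hat U_{k\ell}+s\hat V_{k\ell}\big)(\ell t-ks),
\end{equation}
\begin{align*}
U_{k\ell}&=J\psi_{-\ell}\otimes\big(i(\ell-k)A_kG_{\ell-k}+B_kG'_{\ell-k}-1_{k=0}\,e_1G_\ell\big),\\
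V_{k\ell}&=-i(\ell-k)J\psi_{-\ell}\otimes B_kG_{\ell-k}.
\end{align*}
These functions are supported in $I$, because they involve $G_0$ only through $G_0'$. By \eqref{analytic},
\begin{equation}\label{estUV}
\|U_{k\ell}\|_n+\|V_{k\ell}\|_n\le\Lambda_ne^{-c_0(|k|+|\ell|)}\|G_*\|_{n+1},
\end{equation}
and $G_*$ may be replaced by $g_*$ when $k\ne\ell$.

The terms with $k=\ell$ form a convolution kernel $K_*(t)=1_{t\ge0}\sum_\ell\hat U_{\ell\ell}(\ell t)$. By Lemma \ref{ipp},
\begin{equation}\label{estK}
\|K_*-K\|_{L^1}\le C\|g_*\|_3,\qquad\|t^nK_*\|_{L^1}\le\Lambda_n\|G_*\|_{n+3}.
\end{equation}
The terms with $k/\ell<1$ are nonresonant by \eqref{nonres}. The terms with $k/\ell>1$ are the echoes.

\subsection{Linear estimates}\label{linear}

Let $T\ge1$ and suppose that $\|g_*\|_3\le C\varrho$. Let $\cR$ be the convolution inverse of $\delta_0-K_*$ given by Lemma \ref{resolvent}.

We first replace the factor $s$ in \eqref{kernel} by a bounded function. Let $\vartheta$ be a real even function whose Fourier transform is Gevrey, supported in $[-p_-/2,p_-/2]$, and equal to $1$ near $0$. Then $\int|y|^n|\vartheta|\,dy\le\Lambda_n$. The function $\varsigma=(s1_{|s|\le2T})*\vartheta$ has Fourier transform supported in $[-p_-/2,p_-/2]$, and
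\begin{equation}\label{varsigma}
\|\varsigma\|_{L^\infty}\le CT,\qquad|\varsigma(s)-s|\le\Lambda_nT^{-n}\quad\text{for }|s|\le T .
\end{equation}
For $k/\ell>1$ we define an operator on bounded integrable functions on the \emph{whole} line by
\begin{equation}\label{Ekl}
E_{k\ell}u(t)=\int_\R\big(\hat U_{k\ell}(\ell t-ks)+\varsigma(s)\hat V_{k\ell}(\ell t-ks)\big)u(s)\,ds,
\end{equation}
and we set $\cE=\sum_{k/\ell>1}E_{k\ell}$.

A \emph{chain} is a sequence $\gamma=(k_j,\ell_j)_{1\le j\le N}$ with $N\ge0$ and $k_j/\ell_j>1$. We write
\[
E_\gamma=\cR E_{k_1\ell_1}\cR\cdots E_{k_N\ell_N}\cR,\qquad
|\gamma|=\sum_j(|k_j|+|\ell_j|),\qquad r_\gamma=\prod_j\frac{\ell_j}{k_j}.
\]
The next lemma is the key point of the paper.

\begin{lemma}\label{chain}
If $E_\gamma\ne0$, then $|\gamma|\ge p_-N^2/4$ and $r_\gamma\ge p_-^2\la\gamma\ra^{-2}$.
\end{lemma}

\begin{proof}
We may assume $N\ge1$. Let $\check u(\nu)=\int e^{i\nu s}u(s)\,ds$ and $\spec u=\operatorname{supp}\check u$. Then $\spec\cR u\subset\spec u$. Moreover
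\begin{equation}\label{Efourier}
E_{k\ell}u(t)=\int_Ie^{-i\ell pt}\big(U_{k\ell}(p)\,\check u(kp)+V_{k\ell}(p)\,(\varsigma u)\check{\ }(kp)\big)\,dp,
\end{equation}
so that
\[
\spec E_{k\ell}u\subset\{\ell p:\ p\in I,\ \operatorname{dist}(kp,\spec u)\le p_-/2\}.
\]
If $E_\gamma\ne0$, there are therefore $p_1,\dots,p_N\in I$ with $|k_jp_j-\ell_{j+1}p_{j+1}|\le p_-/2$ for $j<N$.

Put $\nu_j=|\ell_j|p_j$, $\nu_j'=|k_j|p_j$ and $\nu_{N+1}=\nu_N'$. Since $\nu_j'\ge\nu_j+p_-$, we have $\nu_{j+1}\ge\nu_j+p_-/2$. Thus $|k_j|\ge\nu_j\ge jp_-/2$, which gives the first bound. Next, $\nu_j'\le\nu_{j+1}+p_-/2\le2\nu_{j+1}-\nu_j$, and so
\[
\frac{k_j}{\ell_j}=\frac{\nu_j'}{\nu_j}\le\Big(\frac{\nu_{j+1}}{\nu_j}\Big)^2 .
\]
The product telescopes, and $r_\gamma^{-1}\le(\nu_{N+1}/\nu_1)^2\le(k_N/p_-)^2$.
\end{proof}

We set
\[
\lambda_1=\frac8{c_0p_-},\qquad \cB=\exp\big(\lambda_1\log^2\la\varrho T\ra\big).
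\]
Note that $\lambda_1$ depends only on $\kappa$.

\begin{proposition}\label{green}
Let $u$ be a bounded integrable function on $\R$, and let $\cF=u-K_**u-\cE u$. For $n\ge1$,
\[
T^n|u(T)|\le\Lambda_n\cB\Big(\sup_{t\le T}|t|^n|\cF(t)|+T\big(1+\|G_*\|_{n+3}\big)\sup_\R|\cF|\Big).
\]
\end{proposition}

\begin{proof}
Let $\sum'$ denote the sum over the chains with $E_\gamma\ne0$. By the first bound of Lemma \ref{chain}, for any fixed $C$,
\begin{equation}\label{sum}
{\sum_\gamma}'\,(C\la\varrho T\ra)^Ne^{-c_0|\gamma|/2}\le\sum_{N\ge0}(C'\la\varrho T\ra)^Ne^{-c_0p_-N^2/16}\le C''\cB .
\end{equation}

Let $\mathsf r=\delta_0+|R(y)|\,dy$ and $\mathsf e_j=(|\hat U_{k_j\ell_j}|+CT|\hat V_{k_j\ell_j}|)\,d\xi$. By \eqref{estUV}, \eqref{estK} and Lemmas \ref{ipp} and \ref{resolvent}:
\begin{itemize}
\item $\mathsf r$ has mass at most $C$ and $n$-th moment at most $\Lambda_n\|G_*\|_{n+3}$;
\item $\mathsf e_j$ has mass at most $C\varrho Te^{-c_0(|k_j|+|\ell_j|)}$ and $n$-th moment at most $\Lambda_nT\|G_*\|_{n+3}e^{-c_0(|k_j|+|\ell_j|)}$.
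\end{itemize}
In particular $E_\gamma$ has norm at most $C(C\varrho T)^Ne^{-c_0|\gamma|}$ for the supremum norm. By \eqref{sum}, we may iterate the identity $u=\cR\cF+\cR\cE u$ indefinitely, and $u=\sum'_\gamma E_\gamma\cF$ uniformly on $\R$.

Fix a chain. In each factor \eqref{Ekl}, take $\xi=\ell t-ks$ as the variable of integration. This gives
\[
|E_\gamma\cF(T)|\le\int|\cF(s_N)|\,d\pi,\qquad
d\pi=\mathsf r(dy_0)\prod_{j=1}^N\mathsf e_j(d\xi_j)\,\mathsf r(dy_j),
\]
where $s_0=T-y_0$ and $s_j=(\ell_js_{j-1}-\xi_j)/k_j-y_j$. Since $0<\ell_j/k_j<1$,
\[
|s_N-r_\gamma T|\le Y:=\sum_j|y_j|+\sum_j|\xi_j| .
\]
If $s_N\le T$, we use the second bound of Lemma \ref{chain}, which gives $T\le C\la\gamma\ra^2(|s_N|+Y)$. If $s_N>T$, then $N\ge1$ because $y_0\ge0$, and $Y\ge(1-r_\gamma)T\ge T/|k_1|$. In both cases
\[
T^n|\cF(s_N)|\le(C\la\gamma\ra^2)^n\Big(\sup_{t\le T}|t|^n|\cF(t)|+Y^n\sup_\R|\cF|\Big).
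\]
Now $Y^n\le(2N+1)^n(\sum|y_j|^n+\sum|\xi_j|^n)$, so each term involves the moment of only one factor of $\pi$. Hence
\[
\int Y^nd\pi\le\Lambda_n\la\gamma\ra^{n+1}\,T\big(1+\|G_*\|_{n+3}\big)(C\la\varrho T\ra)^Ne^{-c_0|\gamma|}.
\]
Since $\la\gamma\ra^{3n+1}e^{-c_0|\gamma|/2}\le\Lambda_n$, the result follows from \eqref{sum}.
\end{proof}

\subsection{Estimate of $\beta$}

We freeze the profile at the time $t_0=T^{3/4}$. This is late enough for the quadratic term $\cN$ to be harmless. It is also early enough for the frequencies created before $t_0$ to be much smaller than $T$.

\begin{proposition}\label{key}
Assume \eqref{small} with $T\ge1$. Let $t_0=T^{3/4}$ and $m=\sup_{[t_0,T]}|\beta|$. For $n\ge1$,
\begin{equation}\label{keyest}
|\beta(T)|\le\Lambda_n\cB\Big(\frac{\varrho\,d_n+b_n(t_0)}{T^n}+\frac{d_{n+3}+b_{n+3}(t_0)}{T^{n-2}}\,m+T^4m^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
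Take $G_*=G(t_0)$, and apply Proposition \ref{green} to $u=\beta1_{[t_0,T]}$. We have $\sup_\R|\cF|\le CTm$. For $t_0\le t\le T$, \eqref{volterra} shows that $\cF(t)$ is the sum of the following terms:
\begin{itemize}
\item $\la\sS_tg_*,\psi\ra$, which is at most $\Lambda_nt^{-n}\|g_*\|_n$ by Lemma \ref{ipp};
\item $\cN(t)$, which is at most $CT^4m^2$ by \eqref{estN};
\item the error made in replacing $s$ by $\varsigma(s)$, which is at most $\Lambda_nT^{-n}m$ by \eqref{varsigma};
\item the terms with $k/\ell<1$, and the part $s>t$ of the integrals in $-\cE u$.
\end{itemize}
By \eqref{nonres} and \eqref{estUV}, the terms of the last kind are at most $\Lambda_n|t|^{-n}T^2\|G_*\|_{n+1}m$. For $t<t_0$ we have $\cF(t)=-\cE u(t)$, and the integrals involve only $s>\max(t,0)$. So this last bound applies again.

We have obtained
\[
T^n|\beta(T)|\le\Lambda_n\cB\big(\|g_*\|_n+T^2(1+\|G_*\|_{n+3})m+T^{n+4}m^2\big),
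\]
and we conclude by \eqref{estg}.
\end{proof}

\subsection{End of the proof of Theorem \ref{global}}\label{end}

Let
\[
\lambda_*=\lambda_1+2,\qquad\mu=\lambda-\lambda_1-1,\qquad w(t)=e^{-\mu\log^2\la t\ra}.
\]
The condition $\lambda\ge17\lambda_*$ implies $\frac{17}{16}\mu\ge\lambda$. Suppose that
\begin{equation}\label{boot}
|\beta(t)|\le Q\eps\,w(t)\quad\text{on }[0,T],\qquad
\bar\eps:=Q\eps\Big(1+\int_0^\infty\la s\ra^4w\,ds\Big)\le\varrho_0,
\end{equation}
for some $Q\ge1$. Then \eqref{small} holds, with $\varrho\le\bar\eps$. We claim that there is $T_*$, independent of $Q$ and $\eps$, such that
\begin{equation}\label{improve}
|\beta(T)|\le\tfrac12Q\eps\,w(T)\qquad\text{if }T\ge T_* .
\end{equation}

Let $L=\log T$, and use \eqref{keyest} with $n=\lceil2\lambda L\rceil$. Then
\[
\Lambda_n=e^{o(L^2)},\qquad \cB\le e^{\lambda_1L^2},\qquad T^{-n}d_{n+3}\le e^{-\lambda L^2+O(L)}.
\]
Since $n\ge2\mu L$, the function $s^nw(s)$ is increasing on $[1,t_0]$. Hence
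\[
T^{-n}b_{n+3}(t_0)\le Q\eps\,T^5(t_0/T)^nw(t_0)\le Q\eps\,T^5e^{-(\frac\lambda2+\frac9{16}\mu)L^2}\le Q\eps\,T^5e^{-\lambda L^2}.
\]
Finally $m\le Q\eps\,e^{-\frac9{16}\mu L^2}\le1$, so that $m^2\le Q\eps\,e^{-\lambda L^2}$. Altogether $|\beta(T)|\le Q\eps\,e^{-(\mu+1)L^2+o(L^2)}$, which proves \eqref{improve}.

For $T\le T_*$, \eqref{estg} with $n=0$ gives $|\beta|\le C\|g\|_0\le C(\eps+b_0)$. By Gronwall's lemma, $|\beta(T)|\le C_*\eps$, with $C_*\ge1$ depending on $T_*$ but not on $Q$. We now fix $Q=2C_*/w(T_*)$, and then $\eps_0$ so that $\bar\eps\le\varrho_0$. By continuity, \eqref{boot} holds for all $T$.

We return to the original time. We have $M=1+O(\eps)$ for all times, so $t$ and $\tau$ are comparable. Since $\lambda-\lambda_*<\mu$, this gives \eqref{decay}.

By \eqref{estg}, $\|g(\tau)\|_n\le C_n\eps$ for every $n$. By \eqref{eqG}, $\|\partial_\tau G\|_n\le C_n\la\tau\ra^{n+1}|\beta|$. So $G$ has a limit $G_\infty$, and the following quantities are $O(\eps e^{-\mu'\log^2\la t\ra})$ for every $\mu'<\mu$, with suitable constants $M_\infty-1$, $X_\infty$, $\tau_\infty$ of size $O(\eps)$:
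\[
\|G(\tau)-G_\infty\|_n,\qquad M(t)-M_\infty,\qquad X(t)-\bar vt-X_\infty,\qquad\tau(t)-\sqrt{M_\infty}\,t-\tau_\infty .
\]
The derivatives of $\sS_\tau G_\infty$ grow at most polynomially in $\tau$. Thus \eqref{scat} follows from \eqref{frame}, with
\[
f_\infty(x,v)=\sqrt{M_\infty}\,(\sS_{\tau_\infty}G_\infty)\big(x,v/\sqrt{M_\infty}\big). \tag*{\qed}
\]

\subsection{End of the proof of Theorem \ref{sobolev}}

We run the same argument with $w(t)=\la t\ra^{-\sigma'}$ and $n=\sigma-5$. Let $a=\sigma-\sigma'$, so that $20\le a\le\sigma'$. Under \eqref{boot},
\[
b_n(t_0)\le CQ\eps\,t_0^{a-3},\qquad b_{n+3}(t_0)\le CQ\eps\,t_0^{a},\qquad m\le Q\eps\,t_0^{-\sigma'}.
\]
Then \eqref{keyest} gives
\[
|\beta(T)|\le CQ\eps\,w(T)\,\cB\,\big(T^{\frac{11-a}4}+T^{7-\frac{a+3\sigma'}4}+T^{4-\frac{\sigma'}2}\big)\le CQ\eps\,w(T)\,\cB\,T^{-a/10}.
\]
Suppose that
\[
T\le\bar\eps^{\,-1}\exp\sqrt{a\log(1/\bar\eps)/(20\lambda_1)} .
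\]
If $\bar\eps T\le1$, then $\cB=1$. Otherwise $\cB\le\bar\eps^{\,-a/20}\le T^{a/20}$. So \eqref{improve} holds in this range of $T$, with $T_*$ independent of $Q$ and $\eps$. We fix $Q$ as before. The theorem follows for any $c_1<(20\lambda_1)^{-1/2}$ and $\eps$ small enough. \qed

\section{Proof of Theorem \ref{sharp}}

All the data in this section are even, so $\beta=\beta^1$ and $\psi=\psi^1$ are scalar. We construct a chain of echoes which grows at more than half the maximal linear rate. Quadratic errors then cannot overtake it.

\subsection{Choice of the data}

Fix $p_0$ in the interior of $\omega([-1+\kappa,1-\kappa])$ such that $\eta>0$ on $\{p=p_0\}$, and set $\alpha=-\frac12\log q(p_0)>0$. Let $T$ be large, $L=\log T$, and $\sqrt L\le Z\le L/4$. All estimates below are uniform in $Z$.

We call a quantity \emph{negligible} if it is $O(e^{-cL^4})$. We call a function on $I_0=\{|p-p_0|\le L^{-2}\}$ \emph{tame} if its $C^n$ norm is at most $\Lambda_nL^{C(n+1)}$ for all $n$. Products and derivatives of tame functions are tame, and so are the inverses of tame functions which are bounded away from zero. Lemma \ref{ipp} has the following consequence:
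\begin{equation}\label{loc}
\begin{gathered}
\text{if $\operatorname{supp}a\subset I_0$ and $\|a\|_n\le e^{CL^2}L^{Cn}$ for $n=\lceil L^4\rceil$,}\\
\text{then $|\xi|^3|\hat a(\xi)|$ is negligible for $|\xi|\ge L^{C'}$.}
\end{gathered}
\end{equation}
This applies in particular to tame functions supported in $I_0$.

Let $\chi$ be a real Gevrey function supported in $[-1,1]$ with $\chi(0)=1$, and let $\chi_L(p)=\chi(L^2(p-p_0))$. Put
\[
N=\Big\lfloor\frac Z{16\alpha}\Big\rfloor,\qquad k_j=4N-2j,\qquad T_j=\frac{k_0T}{k_j},
\]
so that $T_0=T$ and $T_N=2T$. We define a background and a wave packet by
\[
g_*=\frac{2e^Z}T\chi_L(p)\cos\big(2(\theta-L^{D}p)\big),\qquad
g_\sharp=2\chi_L(p)\cos\big(k_0(\theta+Tp)\big).
\]
By \eqref{loc}, we can fix the constant $D$ so large that $\int\cos x\;g_*$ and $\sup_{t\ge0}|\la\sS_tg_*,\psi\ra|$ are negligible. The datum is
\[
f^0=\eta+g_*+\delta g_\sharp,
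\]
where $0<\delta\le T^{-5}$ will be chosen later. It is even, and it is nonnegative for large $T$. Since $M(0)-1$ is negligible, so is $\|G(0)-f^0\|_0$.

We use Section \ref{evol} with $t_0=0$ and $G_*=\eta+g_*$. Then $K_*=K$, and the other terms of \eqref{kernel} have $|k-\ell|=2$. They are supported in $I_0$ and are $e^{-c|k|}$ times tame functions. More precisely, \eqref{coef} and \eqref{Bpsi} give, for $|k|\le L^2$,
\begin{equation}\label{UVsharp}
U_{k\ell}=\frac{e^Z}T\,\tilde U_{k\ell},\qquad V_{k\ell}=\frac{e^{Z-2\alpha|k|}}T\,\tilde V_{k\ell},
\end{equation}
with $\tilde U_{k\ell}$ and $\tilde V_{k\ell}$ uniformly tame. Moreover $|\tilde V_{k,k-2}(p_0)|\ge c$ for even $k\ge4$.

\subsection{Linear estimates}

Let $\mu=Z^2/(14\alpha)$ and $w(t)=\la t\ra^\mu$. Note that $1\le w\le e^{CL^3}$ on $[0,3T]$.

\begin{lemma}\label{upper}
If $u$ is bounded and $u(t)=\cF(t)+\int_0^t\cG(t,s)u(s)\,ds$ on $[0,t_1]$, with $t_1\le3T$, then
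\[
\sup_{[0,t_1]}|u|/w\le C\sup_{[0,t_1]}|\cF|/w .
\]
\end{lemma}

\begin{proof}
Since $w$ is nondecreasing, $\cR$ is bounded for this norm. It is thus enough to show that, uniformly for $t\le3T$,
\[
\int_0^t|\cG(t,s)-K(t-s)|\,\frac{w(s)}{w(t)}\,ds=o(1).
\]
The terms with $|k|>L^2$ contribute $O(e^{-cL^2})$. As $e^Z\le T^{1/4}$, the other terms $U_{k\ell}$ contribute $O(L^CT^{-3/4})$. The other terms $V_{k\ell}$ contribute $O(L^CT^{-1/4})$ if $t\le\sqrt T$. By \eqref{loc}, the region $|\ell t-ks|\ge L^{C'}$ gives a negligible contribution.

In the remaining case $t\ge\sqrt T$ and $|\ell t-ks|\le L^{C'}$. By \eqref{nonres}, $k/\ell>1$. Hence $|\ell|=|k|-2$ and $\la s\ra\le t(1-1.9/|k|)$. By \eqref{UVsharp}, the contribution is at most
\[
L^C\sum_{0<|k|\le L^2}e^{Z-2\alpha|k|-1.9\mu/|k|}\le L^{C}e^{Z-2\sqrt{3.8\alpha\mu}}\le L^{C}e^{-Z/25}=o(1). \qedhere
\]
\end{proof}

\begin{lemma}\label{lower}
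There are $\Delta=L^C$ and a real function $u$, with $|u|\le e^{CL^2}$, such that:
\begin{itemize}
\item[(a)] $u(t)-\la\sS_tg_\sharp,\psi\ra-\int_0^t\cG(t,s)u(s)\,ds$ is negligible on $[0,2T+\Delta]$;
\item[(b)] $u$ is negligible on $[0,T-\Delta]$;
\item[(c)] $\max_{|t-2T|\le\Delta}|u(t)|\ge\exp\big((\frac1{32}-o(1))Z^2/\alpha\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $E_{k\ell}$ and $\cE$ are defined by \eqref{Ekl} with $\varsigma(s)=s$, and act on Schwartz functions. We take
\[
u=2\Re\sum_{j=0}^Nu_j,\qquad u_j(t)=\int e^{-ik_jp(t-T_j)}a_j(p)\,dp,
\]
with $a_j$ supported in $I_0$. The operator $1-K*$ multiplies $a_j$ by $\mathcal D_j(p)=D_c(-ik_jp)$. This function is tame because $\eta$ is Gevrey. It is bounded, and bounded away from zero by (P1).

Set $a_0=\chi_LJ\psi_{-k_0}/\mathcal D_0$ and, for $0\le j\le N$,
\[
a_{j+1}=\frac{2\pi}{k_j\mathcal D_{j+1}}\Big(\big(U_{k_jk_{j+1}}+T_jV_{k_jk_{j+1}}\big)a_j+\frac{V_{k_jk_{j+1}}}{ik_j}\,a_j'\Big).
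\]
We have $\spec u_j\subset k_jI_0$, and $kI_0$ meets $k_jI_0$ only if $k=k_j$, because $k_j\le CL$. So \eqref{Efourier} and the identity $k_jT_j=k_{j+1}T_{j+1}$ give $\cE u_j=(1-K*)u_{j+1}$. The operator $\cE$ is real. Therefore
\begin{equation}\label{ideal}
u-K*u-\cE u=\la\sS_tg_\sharp,\psi\ra-2\Re\,(1-K*)u_{N+1}.
\end{equation}

Let $\Omega_j=e^{Z-2\alpha k_j}$, so that $e^{Z/2}\le\Omega_j\le e^Z$. By \eqref{UVsharp}, the recursion has the form
\[
a_0=e^{-\alpha k_0}\mathsf m_{-1},\qquad a_{j+1}=\Omega_j\big(\mathsf m_ja_j+T^{-1/2}(\mathsf u_ja_j+\mathsf v_ja_j')\big),
\]
with uniformly tame $\mathsf m_j,\mathsf u_j,\mathsf v_j$, and $|\mathsf m_j(p_0)|\ge L^{-C}$. Since $N\le CL$, the Leibniz rule gives $\|a_j\|_n\le e^{CL^2}L^{Cn}$ for $j\le N+1$ and $n\le\lceil L^4\rceil$. By \eqref{loc}, there is $\Delta=L^C$ such that $u_j$ and $(1-K*)u_j$ are bounded by a negligible multiple of $|t-T_j|^{-3}$ for $|t-T_j|\ge\Delta$. This proves (b). As $T_{j+1}-T_j\ge cT/L$, it also shows that the last term of \eqref{ideal} is negligible on $[0,2T+\Delta]$.

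To prove (a), we compare $K*u+\cE u$ with $\int_0^t\cG(t,s)u(s)\,ds$. In both, the region $s\le T/2$ gives a negligible contribution. For $s\ge T/2$, the difference consists of the terms with $k/\ell<1$, $s\le t$, and of those with $k/\ell>1$, $s>t$. There $|\ell t-ks|\ge T/2$ by \eqref{nonres}, so these terms are negligible by \eqref{loc}.

To prove (c), we expand the recursion for $a_N$. The term in which the factor $T^{-1/2}$ is never chosen is
\[
e^{-\alpha k_0}\prod_{j=0}^{N-1}\Omega_j\prod_{j=-1}^{N-1}\mathsf m_j .
\]
A term in which it is chosen at $i$ given steps carries at most $i$ derivatives. The Leibniz rule splits it into at most $(2N+2)^i$ products, each differing from the first term in at most $2i$ factors. At $p_0$, its ratio to the first term is thus at most $(L^CT^{-1/2})^i$. These ratios add up to at most $(1+L^CT^{-1/2})^N-1=o(1)$. Since $\log L=o(Z)$, we obtain
\[
|a_N(p_0)|\ge\tfrac12e^{-\alpha k_0}e^{NZ/2}L^{-C(N+1)}=\exp\big((\tfrac1{32}-o(1))Z^2/\alpha\big).
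\]
The spectrum of $\bar u_N$ is negative, so $\|2\Re u_N\|_{L^1}\ge|\check u_N(k_Np_0)|=2\pi|a_N(p_0)|/k_N$. Up to a negligible error, this mass lies in $|t-2T|\le\Delta$, where the other $u_j$ are negligible. This proves (c).
\end{proof}

\subsection{End of the proof of Theorem \ref{sharp}}

Let $t_*$ be a point where $|u|w^{-1/2}$ reaches its maximum $H$ on $[0,2T+\Delta]$. By Lemma \ref{lower}(c),
\begin{equation}\label{H}
Hw(T-\Delta)^{1/2}\ge\exp\Big(\big(\tfrac1{32}-\tfrac{\log2}{28}-o(1)\big)\frac{Z^2}\alpha\Big)\ge e^{Z^2/(200\alpha)}.
\end{equation}
In particular $H\ge e^{-CL^3}$, so $t_*\ge T-\Delta$ by Lemma \ref{lower}(b). We choose
\[
\delta=\frac{T^{-5}}{|u(t_*)|},\qquad y(t)=\delta Hw(t)^{1/2}=T^{-5}\Big(\frac{w(t)}{w(t_*)}\Big)^{1/2}.
\]
Then $\delta|u|\le y\le T^{-5}$ on $[0,t_*]$, with equalities at $t_*$. By \eqref{H},
\begin{equation}\label{delta}
e^{-CL^2}\le\delta\le T^{-5}e^{-Z^2/(200\alpha)},\qquad \delta\le y(t)\quad\text{for }t\ge T-\Delta .
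\end{equation}
Also $y\ge e^{-CL^3}$, so negligible quantities are much smaller than $y^2$.

Suppose that $|\beta|\le2y$ on $[0,t_1]$, with $t_1\le t_*$. This holds for small $t_1$, since $\beta(0)$ is negligible. Then $b_0(t_1)\le CT^{-3}$, so Section \ref{evol} applies. By \eqref{volterra} and Lemma \ref{lower}(a), the difference $\tilde\beta=\beta-\delta u$ solves the equation of Lemma \ref{upper} with the source $\cN$ plus a negligible term. By \eqref{estN},
\[
|\cN(t)|\le CT^2m(t)\big(\delta+T^2m(t)\big),\qquad m(t)=\sup_{[0,t]}|\beta| .
\]

For $t\le T-\Delta$, this gives $|\cN(t)|\le CT^{-1}\sup_{[0,t]}|\tilde\beta|$ up to a negligible term. By Lemma \ref{upper}, $\tilde\beta$ and $\cN$ are negligible on this interval. For $t\ge T-\Delta$, \eqref{delta} gives $|\cN|\le CT^4y^2$. Now $y^2$ is a constant multiple of $w$. Hence Lemma \ref{upper} yields
\[
|\tilde\beta|\le CT^4y^2\le CT^{-1}y\qquad\text{on }[0,t_1].
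\]
By continuity we can take $t_1=t_*$, and we get $|\beta(t_*)|\ge\frac12T^{-5}$. Up to this time $M=1+O(T^{-4})$. So the corresponding original time $t$ lies in $[T/2,3T]$, and $|\dot M(t)|=2M^{3/2}|\beta(t_*)|\ge t^{-6}$.

It remains to measure the datum. We have
\[
\|g_*\|_n\le\Lambda_nL^{Cn}e^Z/T,\qquad \|g_\sharp\|_n\le\Lambda_n(TL)^n .
\]

For (i), take $Z=L/4$. For fixed $\lambda$,
\[
\|g_*\|_{\cA_\lambda}\le T^{-3/4}e^{C\log^2L},\qquad
\delta\|g_\sharp\|_{\cA_\lambda}\le Ce^{2\lambda L^2-L^2/(3200\alpha)}.
\]
Both tend to zero as $T\to\infty$ if $\lambda=\lambda_\sharp:=10^{-4}/\alpha$.

For (ii), take $Z=C_0\sqrt{\sigma L}$ with $C_0=\max(1,\sqrt{200\alpha})$. Then $\delta\le T^{-5-\sigma}$ by \eqref{delta}, and so $\|f^0-\eta\|_{H^\sigma}\le e^{2Z}/T$ for large $T$. Given a small $\eps$, we choose $T$ large with $e^{2Z}/T=\eps$. Then $L\le2\log(1/\eps)$, and
\[
\frac1\eps\le\frac T2\le t\le3T\le\frac3\eps\exp\Big(2C_0\sqrt{2\sigma\log(1/\eps)}\Big).
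\]
This proves (ii) with $C_1=3C_0$. \qed

\begin{thebibliography}{99}

\bibitem{Bed} J. Bedrossian, \emph{Nonlinear echoes and Landau damping with insufficient regularity}, Tunis. J. Math. 3 (2021), 121--205.

\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, \emph{Landau damping: paraproducts and Gevrey regularity}, Ann. PDE 2 (2016), Art. 4.

\bibitem{BGHP} D. Bian, E. Grenier, W. Huang and B. Pausader, \emph{Stability and instability of small inhomogeneous steady states of the Vlasov--HMF model}, arXiv:2612.06658.

\bibitem{BF} P. F. Byrd and M. D. Friedman, \emph{Handbook of elliptic integrals for engineers and scientists}, Springer, 1971.

\bibitem{CL} S. Chaturvedi and J. Luk, \emph{Linear and nonlinear phase mixing for the gravitational Vlasov--Poisson system under an external Kepler potential}, arXiv:2409.14626.

\bibitem{FHR} E. Faou, R. Horsin and F. Rousset, \emph{On linear damping around inhomogeneous stationary states of the Vlasov-HMF model}, J. Dynam. Differential Equations 33 (2021).

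\bibitem{FR} E. Faou and F. Rousset, \emph{Landau damping in Sobolev spaces for the Vlasov-HMF model}, Arch. Ration. Mech. Anal. 219 (2016), 887--902.

\bibitem{FRS} E. Faou, F. Rousset and T. Seetohul, \emph{Large time nonlinear dynamics close to inhomogeneous stationary states of the Vlasov-HMF model}, arXiv:2609.16998.

\bibitem{GNR} E. Grenier, T. T. Nguyen and I. Rodnianski, \emph{Landau damping for analytic and Gevrey data}, arXiv:2004.05979.

\bibitem{GLS} G. Gripenberg, S.-O. Londen and O. Staffans, \emph{Volterra integral and functional equations}, Cambridge University Press, 1990.

\bibitem{GS} Y. Guo and W. Strauss, \emph{Instability of periodic BGK equilibria}, Comm. Pure Appl. Math. 48 (1995), 861--894.

\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, \emph{Nonlinear Landau damping and wave operators in sharp Gevrey spaces}, arXiv:2405.04473.

\bibitem{Luo} Y. Luo, \emph{Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold}, arXiv:2611.25540.

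\bibitem{MV} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011), 29--201.

\bibitem{Zil} C. Zillinger, \emph{On echo chains in Landau damping: self-similar solutions and Gevrey 3 as a linear stability threshold}, arXiv:2001.00513.

\end{thebibliography}

\end{document}
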